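\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title[Restriction in arbitrary co-dimension]{Sharp Fourier restriction estimates for quadratic surfaces of arbitrary co-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\II{\mathbb{I}}
\def\mc{\mathcal}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\CAP}{Cap}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
We prove the Fourier restriction conjecture, off the scaling line, for almost every $d$-dimensional quadratic surface of co-dimension $k$ with $d\ge 8k^3$, and for every diagonalizable quadratic surface that satisfies the Christ--Mockenhaupt condition. For co-dimension two in $\R^5$ this gives the optimal exponent $10/3$.
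\end{abstract}

\maketitle

\section{Introduction}

Fix integers $d,k\ge1$, put $n=d+k$, and let $Q=(Q_1,\dots,Q_k)$ be a tuple of real quadratic forms on $\R^d$. For $t\in\R^k$ we write $A(t)$ for the Hessian matrix of $t\cdot Q$, and $P(t)=\det A(t)$. The surface parametrized by $\Sigma(\xi)=(\xi,Q(\xi))$ has the extension operator
\[
Ef(x)=\int_{[-1,1]^d}f(\xi)e^{ix\cdot\Sigma(\xi)}\,d\xi,\qquad x=(y,t)\in\R^d\times\R^k .
\]
The restriction problem asks for which $(p,q)$ one has
\begin{equation}\label{res}
\|Ef\|_{L^q(\R^n)}\le C_{p,q,Q}\|f\|_{L^p}.
\end{equation}

We call $Q$ \emph{diagonalizable} if one complex linear change of variables makes all the $Q_j$ diagonal. The (CM) condition, named after Christ \cite{Ch1,Ch2} and Mockenhaupt \cite{Mo}, is
\[
\int_{S^{k-1}}|P|^{-\gamma}\,d\sigma<\infty\quad\text{for all }0<\gamma<k/d .
\]
For $k\ge2$ we also use a genericity condition (G), which has three parts.
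\begin{itemize}
\item[(G1)] If $t,u\in\C^k$ are linearly independent, then $\tau\mapsto P(t+\tau u)$ vanishes to order at most $2k-3$ at $0$.
\item[(G2)] If $t_0,t_1,t_2\in\C^k$ are linearly independent, then $P(t_0+\tau t_1+\tau^2t_2)\not\equiv0$.
\item[(G3)] $|P|^{-\gamma}$ is integrable on $S^{k-1}$ for all $0<\gamma<1$.
\end{itemize}

\begin{thm}\label{main}
Assume one of the following.
\begin{itemize}
\item[(i)] $Q$ is diagonalizable and satisfies (CM).
\item[(ii)] $k\ge2$, $d\ge8k^3$, and $Q$ satisfies (G).
\end{itemize}
Then \eqref{res} holds whenever
\begin{equation}\label{range}
q>2+\frac{2k}{d}\qquad\text{and}\qquad \frac dp+\frac{d+2k}{q}<d .
\end{equation}
\end{thm}

The next two theorems show how large these classes are, and that \eqref{range} is optimal apart from the scaling line.

\begin{thm}\label{classes}
\hfill
\begin{itemize}
\item[(1)] If $k=2\le d$ and $P$ has $d$ simple zeros in $\C\mathbb P^1$, then (i) holds. This applies to every pair with $d=3$ that satisfies (CM).
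\item[(2)] If $k\ge2$ and $d\ge3k$, then Lebesgue almost every $Q$ satisfies (G).
\end{itemize}
\end{thm}

\begin{thm}\label{sharp}
For every $Q$, the estimate \eqref{res} is false if $q\le2+2k/d$ or if $d/p+(d+2k)/q>d$.
\end{thm}

\begin{rem}
Case (i) contains the following surfaces.
\begin{itemize}
\item[(a)] All (CM) surfaces of co-dimension two in $\R^5$, with $q>10/3$.
\item[(b)] For any $k\le d$, the surfaces $Q_j=\sum_ic_{ji}\xi_i^2$ such that no $k\times k$ minor of $(c_{ji})$ vanishes. Indeed, $P$ then has normal crossings on $S^{k-1}$.
\item[(c)] The complex paraboloid in $\C^m$, with $q>2m/(m-1)$. Here $P=c|t|^d$.
\item[(d)] For $k=1$, paraboloids of every dimension and signature. This is Stein's restriction conjecture for these hypersurfaces, off the scaling line.
\end{itemize}
We do not treat the scaling line, surfaces that fail (CM), or non-diagonalizable surfaces outside (ii).
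\end{rem}

In co-dimension two, Christ and Mockenhaupt characterized the optimal $L^2$ estimate by (CM). In $\R^5$, after work of Oberlin \cite{Ob}, Guo and Oh \cite{GO} obtained $q>4$ for all irreducible pairs and suggested that $q>10/3$ should hold under (CM). That question is the starting point of this paper. Duncan and Vargas \cite{DV} recently reached $q=4$. Complex hypersurfaces were studied in \cite{BLL,LL}, and sharp results for some other surfaces are in \cite{BL,CMP}. Gan, Guth and Oh \cite{GGO} gave estimates in every co-dimension. For their ``good'' surfaces, which belong to (b) with $k=2$, they reached $2+6/d+O(d^{-2})$, the conjecture being $2+4/d$. For hypersurfaces, see Wang and Wu \cite{WW} for partial results in all dimensions. The full range in $\R^3$ appears in preprints of OpenAI \cite{OA} and, for the hyperbolic paraboloid, Temur \cite{Te}. None of these restriction estimates, and no Kakeya or decoupling theorem, is used below.

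\medskip

\noindent{\bf Outline of paper.} Sections \ref{s:alg} and \ref{s:ex} prove Theorems \ref{classes} and \ref{sharp}. Section \ref{s:red} reduces Theorem \ref{main} to a bound for $\int_K|Ef|^2$ in terms of $|K|$, which we prove in three steps.

In Section \ref{s:pot} we attach to $K$ a plurisubharmonic function $\Phi$ of $n$ quaternionic variables. It plays the part of the auxiliary polynomial in the arguments of Dvir \cite{Dv} and Arsovski \cite{Ar}, which motivated the construction. The potential theory is that of Alesker \cite{A1,A2}.

Sections \ref{s:hodge} and \ref{s:weight} contain the central step. They bound $\int_K|Ef|^2$ by $\int|f|^2D$, where $D(\xi)$ measures the flux of $\Phi$ at infinity in the normal plane at $\xi$. We encode $f$ as a closed form in a complex of Landau--Ginzburg type (compare \cite{Wi,CV}), and use the Hodge--Riemann relations for the metric $\Hess\Phi$. The underlying K\"ahler identities are a version of those of Verbitsky \cite{Ve}. This step makes no assumption on $Q$.

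Curvature enters in Section \ref{s:flux}, where we estimate $\|D\|_{n/k}$.

\medskip

\noindent{\bf Notation.} Constants may depend on $Q$ and $\epsilon$, and $\langle X\rangle=(1+|X|^2)^{1/2}$. We write $\HH$ for the quaternions and $\II=\Im\HH\cong\R^3$. The space $\HH^m$ is a right vector space. Real linear maps, such as $A$, are extended to complex and quaternionic arguments by linearity. If $Z\in\II^k$ and $e\in\R^3$, then $Z\cdot e=(Z_j\cdot e)_j\in\R^k$.

\section{Linear algebra: Proof of Theorem \ref{classes}}\label{s:alg}

For item (1), choose coordinates in $t$ so that $A_1=A(1,0)$ is invertible, and let $A_2=A(0,1)$. The matrix $A_1^{-1}A_2$ has distinct eigenvalues, so its eigenvectors are orthogonal for both forms. Simple zeros give the integrability of $|P|^{-\gamma}$ for all $\gamma<1$, hence (CM). If $d=3$, then (CM) excludes a repeated real zero, and a real cubic has no repeated non-real zero.

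For item (2) we use a theorem of Waterhouse \cite{Wa}: the pairs of complex symmetric $d\times d$ matrices with $\det(B_0+\tau B_1)\equiv0$ form a cone of co-dimension $d+1$. This cone is cut out by the $d+1$ coefficients of the determinant. Therefore the first $2k-2$ coefficients cut out a cone of co-dimension $2k-2$. The failure of (G1) at $(t,u)$ depends only on the flag $\C t\subset\C t+\C u$, and these flags form a variety of dimension $2k-3$. So the complex tuples that fail (G1) lie in a proper subvariety.

The cone $\det(B_0+\tau B_1+\tau^2B_2)\equiv0$ meets the subspace $B_2=0$ in co-dimension $d+1$, and so has co-dimension at least $d+1>3k$. The same count now gives (G2) outside a proper subvariety. The real points of such subvarieties have measure zero.

Finally, the determinant is affine in the last diagonal entry, with a principal minor as leading coefficient. By induction on $d$, $\mathbb E|\det B|^{-\gamma}<\infty$ for a Gaussian real symmetric matrix $B$ and $\gamma<1$. Fubini's theorem gives (G3) almost surely. This proves Theorem \ref{classes}.

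\medskip

We record two lemmas for Section \ref{s:flux}. For $Z\in\II^k$ define
\[
\kappa(Z)=\max\{|P(Z\cdot e+iZ\cdot e')|:\ e,e'\in\R^3\text{ orthonormal}\}.
\]

\begin{lem}\label{zone}
Assume (G). Let $|Z|\simeq1$, $0<\eta\lesssim1$ and $\kappa(Z)\le\eta^{2k-3}$. Then $Z$ is within $O(\eta)$ of $t\,\II$ for some $t\in S^{k-1}$ with $|P(t)|\lesssim\eta$.
\end{lem}

\begin{proof}
Choose an orthonormal basis $e_j$ of $\R^3$ such that the vectors $Z^j=Z\cdot e_j$ are orthogonal, with decreasing lengths. Put $s=|Z^2|$. It suffices to prove $\kappa(Z)\gtrsim s^{2k-3}$, because $|P(Z^1)|\lesssim\kappa(Z)+s$. With $e=e_1$ and $e'=\cos\theta\,e_2+\sin\theta\,e_3$ we get
\[
|P(Z^1+e^{i\theta}u_++e^{-i\theta}u_-)|\le\kappa(Z),\qquad u_\pm=(iZ^2\pm Z^3)/2 .
\]
The $j$-th Fourier coefficient in $\theta$ is the coefficient of $\tau^j$ in $P(Z^1+\tau u_+)$, up to $O(s^{j+2})$. Since $u_+\perp Z^1$ and $|u_+|\simeq s$, (G1) and compactness give the claim for $s\le s_0$. If $s\ge s_0$, the image of the null cone of $\C^3$ under $Z$ is a plane or the cone over a smooth conic. So $\kappa(Z)>0$ by (G1) and (G2), and $\kappa(Z)\gtrsim1$ by compactness.
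\end{proof}

In the second lemma $A$ may be any linear family of real $d\times d$ matrices.

\begin{lem}\label{tri}
Let $Z\in\HH^k$ with $\kappa(\Im Z)>0$, and define $T:\R^{2d}\to\HH^d$ by $T(b,\xi)=b-A(Z)\xi$. There are orthonormal coordinates $w\in(\R^2)^d$, and quaternionic unitary coordinates on $\HH^d$, in which
\[
(Tw)_i=\sum_{j\ge i}T_{ij}w_j .
\]
If $T_{ii}:\R^2\to\HH$ multiplies areas by $a_i$, then $\prod_ia_i\ge\kappa(\Im Z)$.
\end{lem}

\begin{proof}
Let $\HH$ act on $\C^2$ by $2\times2$ complex matrices. For a unit vector $\sigma\in\C^2$, the map $h\mapsto h\sigma$ is an isometry $\HH\to\C^2$. Given any real linear $T:\R^{2d}\to\HH^d$, let $\Delta_T(\sigma)$ be the determinant of the complex linear extension of $w\mapsto T(w)\sigma\in(\C^2)^d$. It is a binary form of degree $2d$. For our $T$, splitting $\C^2$ along $\sigma$ and $\sigma^\perp$ makes this map block triangular, with diagonal blocks $I$ and $-A(\Im Z\cdot(e+ie'))$, and every orthonormal pair $e,e'$ occurs. Thus $\max_{|\sigma|=1}|\Delta_T|=\kappa(\Im Z)$.

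Suppose $\Delta_T\not\equiv0$, so that $T$ is injective. Take a zero $\sigma\neq0$ of $\Delta_T$ and a kernel vector $w+iw'$. By injectivity, $w$ and $w'$ are linearly independent. Let $h\in\HH$ satisfy $h\sigma=i\sigma$. Then $Tw=-(Tw')h$, so $T$ maps a real plane into a quaternionic line. Take these as first coordinates. Then $|\Delta_T|=|\Delta_{T_{11}}||\Delta_{T'}|$, where $T'$ is the quotient map, and $|\Delta_{T_{11}}|\le a_1$ on the unit sphere. Induction on $d$ completes the proof.
\end{proof}

\section{Examples: Proof of Theorem \ref{sharp}}\label{s:ex}

Both examples are classical. Let $f\neq0$ be smooth and supported in $(-1,1)^d$. By Plancherel's theorem and integration by parts, $\int_{|y|\le C\langle t\rangle}|Ef(y,t)|^2dy\gtrsim1$. Hence $\int|Ef|^qdy\gtrsim\langle t\rangle^{-k}$ for $q=2+2k/d$, and $Ef\notin L^q$. As $Ef$ is bounded, smaller $q$ fail as well.

If $f$ is the indicator of $[0,\delta]^d$, then $|Ef|\gtrsim\delta^d$ for $|y|\le c/\delta$, $|t|\le c/\delta^2$. So \eqref{res} forces $\delta^{d-(d+2k)/q}\lesssim\delta^{d/p}$, which is the other condition.

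\section{Interpolation and epsilon removal}\label{s:red}

Put $p_0=2n/d$. We will prove that for every $\epsilon>0$, every large $R$, every union $K\subset B_R$ of lattice unit cubes, and every smooth $f$ supported in a fixed cube,
\begin{equation}\label{goal}
\int_K|Ef|^2\lesssim R^\epsilon|K|^{k/n}\|f\|_{p_0}^2 .
\end{equation}
Here and below the integral defining $Ef$ is taken over that cube.

Inequality \eqref{goal} is a weak $\ell^{n/d}$ bound for the integrals of $|Ef|^2$ over unit cubes. The strong bound follows with a logarithmic loss. Bernstein's inequality and density then give $\|Ef\|_{L^{p_0}(B_R)}\lesssim R^\epsilon\|f\|_{p_0}$ for all $f$ and all balls of radius $R$.

By \cite[Theorem 4.1]{GO}, which extends Tao's lemma \cite{Ta}, this local estimate implies the global $L^{p_0}\to L^q$ estimate for all $q>p_0$, provided that the Fourier transform of a smooth density on the surface has some power decay. Van der Corput's lemma gives such decay if $A(t)\ne0$ for all $t\ne0$. This holds here: otherwise $P$ would vanish to order $d$ at a point of $S^{k-1}$, which contradicts both (CM) and (G1). Interpolation with the $L^1\to L^\infty$ bound and H\"older's inequality yield \eqref{range}.

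\section{Proof of Theorem \ref{main}: A quaternionic potential}\label{s:pot}

\subsection{Capacities}
An upper semicontinuous function on $\HH^m$ is \emph{psh} if it is subharmonic on every line $X_0+b\HH$. For $C^2$ functions this means that the quaternionic Hessian $\Hess\varphi$, whose value on $b$ is the Laplacian of $h\mapsto\varphi(X_0+bh)$, is non-negative. We use the following results.
\begin{itemize}
\item[(P1)] \cite{A1} A continuous psh function has a Monge--Amp\`ere measure $\MA(\varphi)\ge0$. It is local, is weakly continuous under locally uniform limits, and equals the Moore determinant of $\Hess\varphi$ for smooth $\varphi$. In particular it is superadditive and homogeneous of degree $m$. Its mass on a unit ball is $O(1)$ if $|\varphi|\le1$ on the doubled ball.
\item[(P2)] \cite{A2} On a ball, $\MA(u)=F$ has a continuous psh solution with zero boundary values, for every continuous $F\ge0$.
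\item[(P3)] \cite{A1,WZ} Let $u,u'$ be psh and continuous on a closed ball, with $u\ge u'$ on the boundary. Then $\int_{\{u<u'\}}\MA(u')\le\int_{\{u<u'\}}\MA(u)$. If also $\MA(u)\le\MA(u')$, then $u\ge u'$.
\end{itemize}
We regard a function on $\II^m$ as a function on $\HH^m$ that does not depend on the real parts. The Hessian of $F(|X|^2)$, $X\in\II^m$, has eigenvalues $6F'$ and $6F'+4|X|^2F''$. For example, $-|X|^{-1}$ is psh and $-\langle X\rangle^{-1}$ is strictly psh.

For $S\subset\HH^m$, let $\CAP(S)$ be the supremum of $\int_S\MA(\varphi)$ over continuous psh $\varphi:\HH^m\to[0,1]$. For $S\subset\II^m$, define $\capa(S)$ in the same way using functions on $\II^m$, the mass being taken per unit volume of the real parts. Both capacities are subadditive. A quaternionic affine map multiplies $\CAP$ by a constant, which is $\prod\rho_i^2$ for the dilation by $(\rho_i)$. Moreover
\[
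\capa(MS)=|\det M|\capa(S)\quad(M\in GL_m(\R)),\qquad \capa(S)\le\CAP(S+[0,1]^m),
\]
and $\capa(S)\lesssim1$ for $S$ in a ball of radius $O(1)$. For such $S$, up to constants, it is enough in either definition that $\varphi$ be psh with oscillation $O(1)$ on the doubled ball. Indeed, $\varphi$ extends after taking its maximum with a suitable $C_1-C_2\langle X\rangle^{-1}$.

We will glue test functions as follows. Let $B_j=\{\|X-c_j\|_j<1\}$ be balls for quaternionic Hermitian norms, such that the $2B_j$ are locally finite with overlap at most $C$. Let $g$ be smooth and psh, with $\Hess g\ge\Hess\|\cdot\|_j^2$ on $2B_j$. If $0\le\varphi_j\le1$ are continuous and psh, put
\begin{equation}\label{glue}
\psi=Cg+\sum_j\big(\varphi_j+1-\|X-c_j\|_j^2\big)_+ .
\end{equation}
Then $\psi$ is psh and $\MA(\psi)\ge\sum_j1_{B_j}\MA(\varphi_j)$. This is because $\psi$ is locally a psh function plus a sum of terms $\max(\varphi_j+1,\|X-c_j\|_j^2)$.

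\begin{lem}\label{add}
Let $0<\rho<1$, and let $c_j$ be $\rho$-separated points of a real affine $2$-plane $V\subset\HH$. If $S_j\subset\{X\in\HH^n:|X|\lesssim1,\ |X_i-c_j|\lesssim\rho\}$ for one fixed $i$, then
\[
\sum_j\CAP(S_j)\lesssim\log^n(2/\rho)\CAP\Big(\bigcup_jS_j\Big).
\]
\end{lem}

\begin{proof}
Use \eqref{glue} with $g$ a multiple of $|X|^2+\log(1+\dist(X_i,V)^2/\rho^2)$. Then $\psi$ has oscillation $O(\log(2/\rho))$ on bounded balls.
\end{proof}

\subsection{A majorant for $K$}
Embed $\R^n$ in $\II^n$ along the first axis of $\II$. From now on $B$ denotes a ball in $\HH^n$ of large fixed radius about $0$. When a subset of $\II^n$ is intersected with $B$, its real parts are understood to be arbitrary.

\begin{prop}\label{major}
There is a smooth $\Psi>0$ on $\II^n$ such that $-\Psi$ is psh, $\Psi\gtrsim1$ within distance $1$ of $K$,
\begin{equation}\label{sym}
|\nabla^j\Psi(X)|\lesssim_j\langle X/R\rangle^{-1-j},
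\end{equation}
and for all $\lambda>0$ and $M\in GL_n(\R)$,
\begin{equation}\label{weak}
\CAP\big(B\cap M^{-1}\{\Psi>\lambda\}\big)\lesssim|K|\lambda^{-n}|\det M|^{-1}.
\end{equation}
\end{prop}

\begin{proof}
Let $F\ge0$ be continuous on $\II^n$, with $\int F\lesssim|K|$, and equal to a large constant within distance $2$ of $K$. Let $u_T$ be the solution given by (P2) on the ball of radius $T$ in $\HH^n$. By (P3),
\begin{equation}\label{mono}
u_{T'}(X+a)\le u_T(X)\qquad(a\in\Re\HH^n,\ |a|\le T'-T).
\end{equation}
Comparison with $|X-X_0|^2-1$ gives $u_T(X_0)\le-1$ if $\dist(\Im X_0,K)\le1$ and $T$ is large. So
\[
\Psi_0=\lim_{T\to\infty}\min(-u_T,\ 1,\ 2R/|\Im X|)
\]
is a function on $\II^n$, it equals $1$ within distance $1$ of $K$, and $-\Psi_0$ is psh.

We check \eqref{weak} for $\Psi_0$. Let $S$ be a compact subset of the set in question and let $0\le\varphi\le1$ be a test function. Apply \eqref{glue} to the translates of $\varphi$ and $B$ by a real lattice $C\mathbb Z^n$, with $g$ a multiple of $-\langle\Im X\rangle^{-1}$. After normalizing, we get a psh $\psi$ with $-1\le\psi\le0$ whose mass on each translate of $S$ is $\gtrsim\int_S\MA(\varphi)$. For some $T$ we have $u_T<-\lambda$ on $MS$. By \eqref{mono}, for large $T'$ the set $\{u_{T'}<\lambda\psi\circ M^{-1}\}$ contains the images under $M$ of $\gtrsim T'^n/|\det M|$ of these translates. By (P3),
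\[
\lambda^n|\det M|^2\,\frac{T'^n}{|\det M|}\int_S\MA(\varphi)\lesssim\int\MA(u_{T'})\lesssim T'^n|K| ,
\]
as required.

It remains to smooth. Let $Y$ be a standard Gaussian vector in $\II^n$ and put
\[
U(X,\tau)=\mathbb E\,\Psi_0(X+\sqrt\tau Y),\qquad \tau(X)=1+|X|^2/R^2,\qquad\Psi(X)=U(X,\tau(X)).
\]
As $\Psi_0$ is superharmonic, $\partial_\tau U\le0$ and $\Psi\le\Psi_0$, which gives \eqref{weak}. Differentiating the heat kernel and using $U(X,2\tau)\le\Psi_0(X)$ gives \eqref{sym}. The lower bound near $K$ is clear.

Fix a line $X(h)=X_0+bh$, let $\sigma^2=\tau(X_0)$, and for $c\in\HH$ split $ch=a+a'$ into its real and imaginary parts. The function $h\mapsto\mathbb E\Psi_0(X(h)+Y(\sigma+ch))$ is superharmonic. The vectors $\Im(Y_j(\sigma+ch))$ are independent Gaussians with covariance $(\sigma+a)^2I+|a'|^2I-a'a'^T$. The last two terms are quadratic in $h$, with Laplacian $4|c|^2I$. It follows that $U(X(h),\tau_0(h))$ has non-positive Laplacian at $0$, where $\tau_0=(\sigma+a)^2+\frac23|a'|^2$. Choose $c$ so that $\tau_0$ and $\tau(X(h))$ have the same gradient at $0$. Then $|c|\le|b|/R$, so
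\[
\Delta_h\tau(X(h))=6|b|^2/R^2\ge6|c|^2=\Delta_h\tau_0 .
\]
Since $\partial_\tau U\le0$, we get $\Delta_h\Psi(X(h))\le0$ at $0$. Thus $-\Psi$ is psh.
\end{proof}

\subsection{The potential}
Write $X=(x,x',x'')\in(\R^n)^3=\II^n$ and $\zeta=(x'+ix'')/2\in\C^n$. For a large constant $C$, take a regularized maximum on $|X|\le10R$ of
\[
\sum_a\log(1+|\zeta_a|^2)-C\log R\qquad\text{and}\qquad-4C\langle X/R\rangle^{-1}\log R .
\]
This gives a smooth psh function $-H$ with $H\simeq\langle X/R\rangle^{-1}\log R$. It equals the first function for $|X|\le3R$ and the second for $|X|\ge9R$.

Let $L\gg R$ be a parameter that will tend to infinity while $R$, $K$ and $f$ stay fixed. With $\eta=1/\log R$ and $\theta=1/\log L$, define
\[
\Phi=-\big(\Psi+\langle X\rangle^{-1}\big)^{1-\eta}H^\eta-\langle X\rangle^{-1+\theta}+L^{-1}\log(1+|X|^2/L^2).
\]
Each term is psh, the first because a geometric mean is concave and increasing. For the same reason, $\Hess\Phi\ge\eta(\Psi/H)^{1-\eta}\Hess(-H)$. Put $s(X)=1+\dist(X,K)$. Superharmonicity gives $\Psi\gtrsim s^{-3n}$, and the second term has Hessian $\gtrsim\langle X\rangle^{-5}$. Together with \eqref{sym}, this shows that, uniformly in $L$,
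\begin{equation}\label{near}
(s\log R)^{-C}\lesssim\Hess\Phi\lesssim(s\log R)^{C}.
\end{equation}
The first term of $\Phi$ is a symbol of order $-1$, with bounds depending on $R$. By the formula for radial Hessians,
\begin{equation}\label{far}
(\log L)^{-1}m^{-2}\lesssim\Hess\Phi\lesssim_Rm^{-2},\qquad m(X)=\langle X\rangle\min(\langle X\rangle,L)^{1/2}.
\end{equation}
Finally put $\phi(X)=L\Phi(LX)$. It is bounded above on bounded sets, and
\begin{equation}\label{resc}
|\phi(X)|\lesssim1+L\Psi(LX)\lesssim R,\qquad|\nabla\phi(X)|\lesssim R^C\qquad(|X|\simeq1).
\end{equation}
We write $\lesssim_*$ for an inequality with constant $C_{R,f}(\log L)^C$.

\section{Proof of Theorem \ref{main}: A Hodge--Riemann inequality}\label{s:hodge}

\subsection{The complex}
We work on $\II^n\times\C^d$, with coordinates $(x,\zeta,v)$. A \emph{form} is a complex differential form in $d\zeta,d\bar\zeta,dv,d\bar v$ whose coefficients also depend on $x$. The top degree is $2N$, where $N=2d+k$. The integral of a top form is the Lebesgue integral of its coefficient, in all variables. Let $\partial,\bar\partial$ act in $(\zeta,v)$, let $W=\zeta\cdot\Sigma(v)$, and put
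\begin{align*}
d_0&=\bar\partial+i\sum_ad\zeta_a\wedge\partial_{x_a},&\delta_0&=d_0+dW\wedge,\\
d_1&=\partial+i\sum_ad\bar\zeta_a\wedge\partial_{x_a},&\delta_1&=d_1+d\overline W\wedge .
\end{align*}
On forms with frequency $\Xi\in\R^n$ in $x$,
\begin{equation}\label{freq}
\delta_0=\bar\partial+dW_\Xi\wedge,\qquad\delta_1=\partial+d\overline{W_\Xi}\wedge,\qquad W_\Xi=\zeta\cdot(\Sigma(v)-\Xi).
\end{equation}
Hence $\delta_0^2=\delta_1^2=\delta_0\delta_1+\delta_1\delta_0=0$, and the same holds for $d_0,d_1$.

Let $J$ be the antilinear algebra automorphism with $Jd\bar\zeta=d\zeta$, $Jd\zeta=-d\bar\zeta$, and likewise for $v$. Then $Jd_0=d_1J$, $Jd_1=-d_0J$ and $JdW=-d\overline W$. So for $\alpha$ of degree $j$,
\begin{equation}\label{leib}
\begin{aligned}
d_0(\alpha\wedge J\beta)&=\delta_0\alpha\wedge J\beta-(-1)^j\alpha\wedge J\delta_1\beta,\\
d_1(\alpha\wedge J\beta)&=\delta_1\alpha\wedge J\beta+(-1)^j\alpha\wedge J\delta_0\beta .
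\end{aligned}
\end{equation}
We call a form \emph{closed} if both $\delta_0$ and $\delta_1$ annihilate it.

The coefficients of $d_0d_1\Phi$ are the components of $\nabla_{X_a}\cdot\nabla_{X_b}\Phi$ and $\nabla_{X_a}\times\nabla_{X_b}\Phi$. With the right orientation of $\II$, this form is the quaternionic Hessian written as a $2$-form, as in \cite{AV}. Since $\Phi$ is strictly psh, at each point
\[
\Omega:=d_0d_1(\Phi+|v|^2)=\sum_{j=1}^Ne_j\wedge Je_j
\]
for a basis $e_j,Je_j$ of $1$-forms. We declare this basis orthonormal, and define $L^2$ norms with the volume form $\Omega^N/N!$. For example, if $\Hess\Phi=m^{-2}I$ for a constant $m$, then $|d\zeta_a|=m$, $|dv_a|=1$, and the volume density is $m^{-2n}$. We call this the \emph{$m$-flat} metric.

Let $\Lambda$ be the adjoint of $\Omega\wedge$. As usual these two operators generate an $\mathfrak{sl}_2$, and $\beta$ is called primitive if $\Lambda\beta=0$. If $\alpha,\beta$ have degree $j\le N$ and one of them is primitive, then
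\begin{equation}\label{weil}
(-1)^{j(j-1)/2}\,\alpha\wedge J\beta\wedge\frac{\Omega^{N-j}}{(N-j)!}=(\alpha,\beta)\frac{\Omega^N}{N!}.
\end{equation}
Indeed, both sides see only the primitive parts, the primitive $j$-forms are an irreducible representation of $Sp(N)$, and the identity is clear for $\alpha=\beta=e_1\wedge\dots\wedge e_j$.

\begin{lem}\label{kahler}
We have $\delta_0^*=[\Lambda,\delta_1]$ and $\delta_1^*=-[\Lambda,\delta_0]$.
\end{lem}

\begin{proof}
We follow the classical proof \cite[Proposition 3.1.12]{Hu}. Define $*$ by $\alpha\wedge*\beta=(\alpha,\beta)\Omega^N/N!$. By \eqref{weil}, $J^{-1}*$ sends $\Omega^r\beta$, for $\beta$ primitive of degree $j$, to a universal multiple of $\Omega^{N-j-r}\beta$. By \eqref{leib} and integration by parts, $\delta_0^*=\pm(J^{-1}*)^{-1}\delta_1(J^{-1}*)$, with a sign depending only on the degree.

Since $\delta_1$ commutes with $\Omega\wedge$ and $\Omega^{N-j+1}\beta=0$, we have $\delta_1\beta=\beta'+\Omega\beta''$ with $\beta',\beta''$ primitive. So both $\delta_0^*$ and $[\Lambda,\delta_1]$ send $\Omega^r\beta$ to a combination of $\Omega^{r-1}\beta'$ and $\Omega^r\beta''$ with universal coefficients. The same computation applies, with the same coefficients, to the algebraic pair $e\wedge$, $-Je\wedge$ for any $1$-form $e$. For that pair the identity $(e\wedge)^*=[\Lambda,-Je\wedge]$ is immediate. Hence the coefficients agree. The second identity is proved in the same way.
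\end{proof}

The usual formal consequences follow. The operator $\delta_0$ anticommutes with $\delta_1^*$, the Laplacian $\Delta=\delta_i\delta_i^*+\delta_i^*\delta_i$ does not depend on $i$, and $\Delta$ commutes with $\delta_0$, $\delta_1$ and $\Lambda$. By \eqref{far}, the propagation speed of $\delta_i+\delta_i^*$ is $O_L(\langle X\rangle)$. Chernoff's theorem \cite{Che} therefore shows that this operator and its powers are essentially self-adjoint on $C_c^\infty$. Thus $\delta_i$ and $\Lambda$ commute with the spectral projections of $\Delta$.

\subsection{A spectral gap}
Write $\mc D(\beta)=\|\delta_0\beta\|+\|\delta_0^*\beta\|\simeq\|\Delta^{1/2}\beta\|$.

\begin{lem}\label{gap}
If $\beta$ has degree less than $2d$, then
\[
\|\beta\|\lesssim_*\mc D(\beta),\qquad\|1_{\{|X|\ge L\}}\beta\|\lesssim_*L^{-3/4}\mc D(\beta).
\]
\end{lem}

\begin{proof}
\emph{Step 1: a local estimate.} Let $m\ge1$ be a constant, and let $\beta\in C_c^\infty$ be supported where $|\zeta|\lesssim m$ and $|v-v_0|\le c$, with $c$ small. Consider any metric whose norms agree with the $m$-flat ones up to a factor $\Gamma$ on the support of $\beta$. We claim that, in that metric,
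\begin{equation}\label{loc}
m^{1/2}\|\beta\|\lesssim\Gamma^2\mc D(\beta).
\end{equation}
It suffices to find an operator $\mc H$, of $m$-flat norm $O(m^{-1/2})$ on this region, with $\beta=\delta_0\mc H\beta+\mc H\delta_0\beta$. One then pairs this identity with $\beta$. By Plancherel's theorem we may fix $\Xi$ and use \eqref{freq}.

After a unitary change of coordinates in $\C^n$, $\Sigma'(v_0)=(M,0)$ with $\|M^{-1}\|\le1$. The second derivatives of $\Sigma$ are constant. So there is a holomorphic coordinate $w=v-v_0+O(|v-v_0|^2)$ in which
\[
W_\Xi=\zeta_1\cdot M(w-w_0)+\zeta_2\cdot(F(w)-\Xi_2),\qquad(\zeta_1,\zeta_2)\in\C^d\times\C^k .
\]
Here $w_0,\Xi_2$ are constants, and $F$ is holomorphic and bounded on a fixed ball, uniformly in $v_0$. The support lies in $|w|\le2c$.

If $|w_0|>4c$, the vector field $M^{-T}\bar w_0\cdot\partial_{\zeta_1}/(\bar w_0\cdot(w-w_0))$ is holomorphic, is bounded, and maps $W_\Xi$ to $1$. Contraction with it is the required $\mc H$, and has norm $O(1/m)$.

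If $|w_0|\le4c$, write $F(w)-F(w_0)=F_1(w)(w-w_0)$ and put $u=\zeta_1+M^{-T}F_1(w)^T\zeta_2$. Then
\[
W_\Xi=u\cdot M(w-w_0)+\zeta_2\cdot\mathrm{const}.
\]
Since $|\zeta|\lesssim m$, the metric is comparable to the product metric with $|du|=|d\zeta_2|=m$ and $|dw|=1$. The operator $\delta_0$ is the sum of an operator in $\zeta_2$ and an operator $\delta$ in $(u,w)\in\C^{2d}$. In orthonormal coordinates $s_j$, the latter is $\bar\partial+d(\sum_{j=1}^{2d}\mu_js_j^2/2)\wedge$ with $\mu_j\gtrsim m$.

In one variable, the Laplacian of $\delta$ is the sum of two commuting terms. One is $-\partial_s\partial_{\bar s}+\mu^2|s|^2$, with spectrum $\{\mu,2\mu,\dots\}$. The other is a constant matrix, which is $0$ in degrees $0,2$ and has eigenvalues $\pm\mu$ in degree $1$. Hence the Laplacian of $\delta$ has a kernel only in degree $2d$, and is $\gtrsim m$ on its complement. Let $\mc H$ be $\delta^*$ times the Green operator, acting in $(u,w)$. It anticommutes with the operator in $\zeta_2$, and \eqref{loc} follows.

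\emph{Step 2: the first inequality.} Consider the model metric that is $m_0(X)$-flat at $X$, where $m_0=r\min(r,L)^{1/2}$ and $r=r_0+|X|$. Take a partition of unity $\sum\chi_j^2=1$ adapted to dyadic ranges of $r$ and to small cubes in $v$. The commutators of $\chi_j$ with $\delta_0$ and $\delta_0^*$ have size $O(1+m_0/r)=O(r_0^{-1/4}m_0^{1/2})$. Apply \eqref{loc} to each $\chi_j\beta$ and sum. If $r_0$ is a large constant, the commutators are absorbed and $\|\beta\|\lesssim\mc D(\beta)$ in the model metric.

So the model has a bounded homotopy $\mc H=\delta_0^*\Delta^{-1}$, or equivalently $\Delta^{-1}\delta_0^*$, in these degrees. By \eqref{far} its norm in the metric $\Omega$ is $\lesssim_*1$. Pairing the homotopy identity with $\beta$ gives the first inequality.

\emph{Step 3: the second inequality.} The same partition of unity, used directly in the metric $\Omega$, gives $L^{3/4}\|\beta\|\lesssim_*\mc D(\beta)$ for $\beta$ supported in $|X|\ge L/8$ and $L$ large. Inserting a cutoff, we get for general $\beta$ and $j=0,1,2$
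\[
\|1_{\{|X|\ge2^{-j}L\}}\beta\|\lesssim_*L^{-3/4}\mc D(\beta)+L^{-1/4}\|1_{\{|X|\ge2^{-j-1}L\}}\beta\| .
\]
Chain these three bounds and use Step 2.
\end{proof}

\subsection{The inequality}
For forms of degree $2d=N-k$ put
\[
\mc B(\alpha,\beta)=\frac{(-1)^d}{k!}\int\alpha\wedge J\beta\wedge\Omega^k .
\]

\begin{prop}\label{HR}
Let $\alpha$ and $\gamma$ be Schwartz forms of degrees $2d$ and $2d+2k$. Assume that $\gamma$ is closed and that $\alpha$ is closed on $\{|X|<L\}$. Then
\[
\Big|\int\alpha\wedge J\gamma\Big|^2\lesssim\|\gamma\|^2\big(|\mc B(\alpha,\alpha)|+\varepsilon\|\alpha\|\big),
\]
where $\varepsilon\lesssim_*L^{-3/4}(\|\delta_0\alpha\|+\|\delta_1\alpha\|)$.
\end{prop}

\begin{proof}
Put $\varepsilon=\sum_i\|\Delta^{-1/2}\Lambda\delta_i\alpha\|$. The forms $\Lambda\delta_i\alpha$ have degree $2d-1$ and are supported in $|X|\ge L$. So the bound on $\varepsilon$ follows from Lemma \ref{gap} by duality.

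Let $\Pi_i=\delta_i\delta_i^*\Delta^{-1}$ be the orthogonal projection onto the closure of the range of $\delta_i$. It commutes with $\delta_{1-i}$, $\delta_{1-i}^*$ and $\Pi_{1-i}$. Write $\alpha=\alpha_0+\alpha_1+\alpha_2+\alpha_3$, where
\begin{align*}
\alpha_0&=(1-\Pi_0)(1-\Pi_1)\alpha,&\alpha_1&=\Pi_0(1-\Pi_1)\alpha,\\
\alpha_2&=(1-\Pi_0)\Pi_1\alpha,&\alpha_3&=\Pi_0\Pi_1\alpha .
\end{align*}
By Lemma \ref{kahler}, $(1-\Pi_1)\delta_0^*\alpha=(1-\Pi_1)\Lambda\delta_1\alpha$. Therefore
\[
\|\alpha_1\|=\|\Delta^{-1/2}(1-\Pi_1)\delta_0^*\alpha\|\le\varepsilon ,
\]
and in the same way $\|\alpha_2\|\le\varepsilon$. Both $\delta_0^*$ and $\delta_1^*$ annihilate $\alpha_0$. Hence $\delta_0^*\Lambda\alpha_0=0$ and
\[
\delta_0\Lambda\alpha_0=\Lambda\delta_0\alpha_0=\Lambda\delta_0\alpha-\Lambda\delta_0\alpha_2 .
\]
There are no harmonic forms of degree $2d-2$, so
\[
\|\Lambda\alpha_0\|=\|\Delta^{-1/2}\delta_0\Lambda\alpha_0\|\lesssim\varepsilon+\|\alpha_2\|\lesssim\varepsilon .
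\]
Thus $\beta=\alpha-\alpha_3$ is within $O(\varepsilon)$ of a primitive form.

The form $\alpha_3$ is a limit of forms $\delta_0\psi$ with $\psi\in C_c^\infty$, and $\delta_1\alpha_3=0$. By \eqref{leib}, $\mc B(\alpha_3,\alpha_3)=0$ and $\int\alpha_3\wedge J\gamma=0$. Since $\beta\perp\alpha_3$, \eqref{weil} now gives $\mc B(\alpha,\alpha)=\|\beta\|^2+O(\varepsilon\|\alpha\|)$. Finally, $|\int\alpha\wedge J\gamma|=|\int\beta\wedge J\gamma|\lesssim\|\beta\|\|\gamma\|$.
\end{proof}

\section{Proof of Theorem \ref{main}: A weighted inequality}\label{s:weight}

Write $X=(Y,Z)\in\II^d\times\II^k$, and accordingly $\zeta=(\zeta',z)$. The normal plane of the surface at $\xi$ is $y=-A(t)\xi$. Let $\phi_\xi(Z)=\phi(-A(Z)\xi,Z)$, and define
\[
D_L(\xi)=\int_{\{Z\in\II^k:\,3\le|Z|\le4\}}|\phi_\xi|\;d_0d_1|Z|^2\wedge(d_0d_1\phi_\xi)^{k-1}.
\]

\begin{prop}\label{weighted}
For every $Q$ and every smooth $f$ supported in a fixed cube,
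\[
\int_K|Ef|^2\lesssim(\log R)^C\limsup_{L\to\infty}\int|f(\xi)|^2D_L(\xi)\,d\xi .
\]
\end{prop}

\begin{proof}
\emph{Step 1: Gaussian forms.} For $\Xi=\Sigma(\xi)$ we have $W_\Xi=u\cdot w$, where
\[
(u,w)=\pi_\xi(\zeta,v):=\big(\zeta'+\tfrac12A(z)(v+\xi),\ v-\xi\big).
\]
On $\C^{2d}$ define $\delta_0,\delta_1$ by \eqref{freq} with the function $u\cdot w$. Put
\begin{gather*}
g_j=e^{-|u_j|^2-|w_j|^2},\qquad G_j=g_j\,(du_j-d\bar w_j)\wedge(dw_j-d\bar u_j),\\
G=\bigwedge_jG_j,\qquad V=\sum_jg_j\bigwedge_{i\ne j}G_i .
\end{gather*}
A superscript $\rho$ denotes the pullback under $(u,w)\mapsto(u/\rho,\rho w)$. For one pair of variables, with $a=du-d\bar w$ and $b=dw-d\bar u$, we have $\delta_0g=g(wa+ub)$ and $\delta_1g=-g(\bar ua+\bar wb)$. So $G=g\,a\wedge b$ is closed, and
\[
\delta_0\delta_1g=(|u|^2-|w|^2)G+g\,(du\wedge d\bar u+dw\wedge d\bar w)=\tfrac12\partial_\rho G^\rho\big|_{\rho=1}.
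\]
Hence, in any dimension, $G^\rho$ is closed and $\rho\,\partial_\rho G^\rho=2\delta_0\delta_1V^\rho$. Also $G\wedge JG$ is a non-zero constant times $e^{-2|u|^2-2|w|^2}$ times the top form of $\C^{2d}$. The map
\[
\mc E[F]=\int f(\xi)e^{ix\cdot\Sigma(\xi)}\pi_\xi^*F\,d\xi
\]
commutes with $\delta_0$ and $\delta_1$, because $\pi_\xi$ is holomorphic.

\emph{Step 2: the form $\alpha$.} Let $\vartheta$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
\[
\tilde\alpha=\mc E[G]+2\delta_0\delta_1\int_1^{L^{3/4}}\vartheta(\rho^{-4/3}|Z|)\,\mc E[V^\rho]\,\frac{d\rho}\rho .
\]
This form is closed, and equals $\mc E[G^{\rho}]$ with $\rho=L^{3/4}$ for $|Z|\ge2L$. Let $\alpha=\chi\tilde\alpha$, where $\chi=\chi_0(|Z|/L)$ is a smooth cutoff equal to $1$ for $|Z|\le3L$ and to $0$ for $|Z|\ge4L$.

Let $r=1+|Z|\le5L$ and $\rho=r^{3/4}$. We claim that, in the $\rho^2$-flat metric, for every $\ell$,
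\begin{equation}\label{packet}
|\tilde\alpha|\lesssim_{f,\ell}\rho^d\big(1+|v|+\rho|\Im v|+\rho^{-1}|Y+A(Z)\Re v|\big)^{-\ell}.
\end{equation}
Near the given $Z$, the integral up to $c\rho$ combines with $\mc E[G]$ to give $\mc E[G^{c\rho}]$ when $r$ is large, and the integrand vanishes beyond $C\rho$. The forms $du/\rho$, $\rho\,dw$ and $d_i\vartheta$ have length $O(\rho\langle v\rangle)$, and $d_0d_1\vartheta$ has length $O(\rho^2)$. So $\tilde\alpha$ is an integral over $\xi$ of $e^{ix\cdot\Sigma(\xi)}$ times an amplitude of size $\rho^{2d}$. The amplitude decays rapidly in $u/\rho$ and $\rho w$, and is smooth in $\xi$ at scale $1/\rho$. As $|Z|\le\rho^2$, integration by parts in $\xi$ gives \eqref{packet}.

The square of the right side of \eqref{packet} has integral $O(\rho^{4d})=O(r^{3d})$ in $(Y,v)$. The volume density is $r^{-3n}$, and a dyadic shell in $Z$ has measure $O(r^{3k})$. Each shell therefore contributes $O(1)$. By \eqref{far}, and since $|d_i\chi|\lesssim L^{1/2}$ in the $L^{3/2}$-flat metric,
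\begin{equation}\label{alphanorm}
\|\alpha\|\lesssim_*1,\qquad\|\delta_0\alpha\|+\|\delta_1\alpha\|\lesssim_*L^{1/2}.
\end{equation}

\emph{Step 3: the form $\gamma$.} Let $g=1_KEf$. Fix $b\in C_c^\infty(\R^n)$ equal to $1$ on the relevant part of the surface, and let $\nu$ be $e^{-|z|^2}$ times the top form in $dz,d\bar z$. With $\Xi=(\xi,\xi'')$, put
\[
\gamma=\int\hat g(\Xi)b(\Xi)e^{ix\cdot\Xi}\,\pi_\xi^*G\wedge\nu\,d\Xi .
\]
The form $\gamma$ is closed, because $W_\Xi=u\cdot w+z\cdot(Q(\xi)-\xi'')$ and $\nu$ has top degree in $z$. It is the convolution in $x$ of $g$ with a fixed Schwartz form. As $g$ is supported in $K$, \eqref{near} gives
\begin{equation}\label{gammanorm}
\|\gamma\|^2\lesssim(\log R)^C\int_K|Ef|^2 ,
\end{equation}
uniformly in $L$. The exact part of $\tilde\alpha$ pairs to zero with $\gamma$, by \eqref{leib}. Moreover $\tilde\alpha$ has polynomial growth, uniformly in $L$. Integrating first in $x$, we obtain
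\begin{equation}\label{pair}
\lim_{L\to\infty}\int\alpha\wedge J\gamma=\int\mc E[G]\wedge J\gamma=c\int f(\xi)\overline{\hat g(\Sigma(\xi))}\,d\xi=c\int_K|Ef|^2 ,
\end{equation}
where $c\ne0$ depends only on $d$ and $k$.

\emph{Step 4: the quantity $\mc B(\alpha,\alpha)$.} By \eqref{leib}, $\Theta=\tilde\alpha\wedge J\tilde\alpha$ is annihilated by $d_0$ and $d_1$. Let $\omega=d_0d_1|v|^2$. Write $\Omega^k=\omega^k+d_0d_1\Phi\wedge S$, where $S=\sum_{j<k}\Omega^j\omega^{k-1-j}$. Two integrations by parts give
\[
\int\chi^2\Omega^k\wedge\Theta=\int|v|^2d_0d_1(\chi^2)\wedge\omega^{k-1}\wedge\Theta+\int F\wedge\Theta,\qquad F=\Phi\,d_0d_1(\chi^2)\wedge S .
\]
Both integrands are supported in $3L\le|Z|\le4L$, where $\tilde\alpha=\mc E[G^\rho]$ with $\rho=L^{3/4}$. For a form $F'$ supported there and independent of $y$, Plancherel's theorem gives
\begin{equation}\label{planch}
\int F'\wedge\Theta=(2\pi)^d\int|f(\xi)|^2\Big(\int F'\wedge\pi_\xi^*(G^\rho\wedge JG^\rho)\Big)d\xi ,
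\end{equation}
the inner integral being over $(t,\zeta,v)$. It follows that the first integral above vanishes. For $k\ge2$ this is because $G\wedge JG$ already contains every $dv_a$ and $d\bar v_a$. For $k=1$ it is because $\int d_0d_1(\chi^2)=0$ on $\II$.

In the $L^{3/2}$-flat metric, $F$ and $L\nabla_XF$ are $O_R(\log(2+|X|/L))$. By \eqref{packet}, we may evaluate the coefficients of $F$ at $Y=-A(Z)\Re v$, at the cost of an error $O_{R,f}(L^{-1/4})$. Then \eqref{planch} applies. In its inner integral $v=\xi+O(1/\rho)$, up to Gaussian tails. Wedging with $G\wedge JG$ imposes $dv=0$ and $d\zeta'=-\frac12A(dz)(v+\xi)$, together with the conjugate relations. Up to $o(1)$, the inner integral is therefore a constant times the integral of the pullback of $F$ to $\{Y=-A(Z)\xi,\ v=\xi\}$. Real linear maps commute with $d_0$ and $d_1$. After rescaling by $L$, this pullback is
\[
\phi_\xi\;d_0d_1\big(\chi_0(|Z|)^2\big)\wedge(d_0d_1\phi_\xi)^{k-1}.
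\]
Since $\phi_\xi$ is psh, we conclude that $|\mc B(\alpha,\alpha)|\lesssim\int|f|^2D_L+o(1)$.

Now apply Proposition \ref{HR}. By \eqref{alphanorm}, $\varepsilon\|\alpha\|\lesssim_*L^{-1/4}$, which tends to $0$. Together with \eqref{gammanorm} and \eqref{pair}, this proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{main}: The flux on the normal planes}\label{s:flux}

By Proposition \ref{weighted} and H\"older's inequality, \eqref{goal} follows from
\begin{equation}\label{Dgoal}
\|D_L\|_{n/k}\lesssim R^{C\epsilon}|K|^{k/n}\quad\text{uniformly in }L,
\end{equation}
where $\xi$ ranges over a fixed bounded set.

For dyadic $\lambda\ge1$ let $O_\lambda=\{X:|X|\simeq1,\ 1+|\phi(X)|>\lambda/2\}$, with an open annulus that contains all the points occurring in $D_L$. By \eqref{resc}, this set is empty unless $\lambda\lesssim R$. By \eqref{resc} and \eqref{weak}, its $R^{-C}$-neighbourhood $O_\lambda^+$ satisfies
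\begin{equation}\label{Ocap}
\CAP(B\cap M^{-1}O_\lambda^+)\lesssim|K|\lambda^{-n}|\det M|^{-1}\qquad\text{whenever }\|M\|\lesssim1 .
\end{equation}
(For bounded $\lambda$ this is trivial.) For $\mc Z\subset\II^k$ put
\[
c_{\lambda,\mc Z}(\xi)=\capa\{Z\in\mc Z:(-A(Z)\xi,Z)\in O_\lambda\}.
\]
On the set where $\lambda/2<1+|\phi_\xi|\le\lambda$, use the test function $\max(\phi_\xi/\lambda,-1)+|Z|^2$. For any covering of the shell $3\le|Z|\le4$ by sets $\mc Z$, this gives
\[
D_L\lesssim\sum_{\lambda\lesssim R}\sum_{\mc Z}\lambda^kc_{\lambda,\mc Z}.
\]
We may discard any $\mc Z$ with $\capa(\mc Z)\le R^{-k}$. For the others we use
\begin{equation}\label{interp}
\|c_{\lambda,\mc Z}\|_{n/k}\le\capa(\mc Z)^{d/n}\|c_{\lambda,\mc Z}\|_1^{k/n}
\end{equation}
and the next lemma.

\subsection{Averaging over the planes}

\begin{lem}\label{avg}
Let $A$ be any linear family of real $d\times d$ matrices with norm $O(1)$. Let $O\subset\II^n$ be open, and let $O^+$ contain its $R^{-C}$-neighbourhood. Suppose that $|Z|\lesssim1$ and $\kappa(Z)\ge\kappa$ on $\mc Z$, where $R^{-C}\le\kappa\le1$. Then
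\[
\int_{|\xi|\lesssim1}\capa\{Z\in\mc Z:(-A(Z)\xi,Z)\in O\}\,d\xi\lesssim R^{C\epsilon}\kappa^{-4k-1}\CAP(B\cap O^+).
\]
\end{lem}

\begin{proof}
We work in $\HH^n$. For $w=(b,\xi)$ in a bounded subset of $\R^{2d}$, put $Y_w(Z)=b-A(Z)\xi$. Cover $\mc Z+[0,1]^k$ by $O((R^\epsilon/\kappa)^{4k})$ balls of radius $\kappa R^{-\epsilon}$ centred on this set. Fix one of them, with centre $Z_0$, and let $S_w$ be the set of its points $Z$ with $(Y_w(Z),Z)\in O$. This set does not depend on $b$. It suffices to show
\begin{equation}\label{avg1}
\int\CAP(S_w)\,dw\lesssim(\log R)^{C/\epsilon}\kappa^{-1}\CAP(B\cap O^+).
\end{equation}

Use the coordinates of Lemma \ref{tri} at $Z_0$, and replace $a_i$ by $\min(1,a_i)$. The least singular value of $T_{ii}$ is $\gtrsim a_i$, and $\prod a_i\gtrsim\kappa$. For $m\ge0$ let $\rho_i(m)$ be
\[
\min\Big(1,\ R^{-m\epsilon}\prod_{j>i}a_j^{-1}\Big),
\]
rounded to a power of $2$. A \emph{cell} of size $(\rho_1,\dots,\rho_d)$ is the set of $w$ for which each $T_{ii}w_i$ lies in a given dyadic square of side $\rho_i$ in the plane $T_{ii}(\R^2)$. Start with the $O(1)$ cells of size $(1,\dots,1)$. For $m=1,2,\dots$, and for $i=d,d-1,\dots,1$ in turn, subdivide by reducing $\rho_i$ from $\rho_i(m-1)$ to $\rho_i(m)$. After $O(1/\epsilon)$ steps we reach sizes $\rho_i^*\ll R^{-C}$. To a cell $q$ attach the set
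\[
S(q)=\{(Y_w(Z)+Y,Z):\ w\in q,\ Z\in S_w,\ |Y_i|<\rho_i^*\}\subset B\cap O^+ .
\]

Consider a non-trivial step $(m,i)$, a cell $q$ of current size $(\rho_j)$, and points $w,w'\in q$. Since $|w_j-w_j'|\lesssim\rho_j/a_j$, we have $|w-w'|\lesssim R^{-(m-1)\epsilon}/\kappa$. Therefore
\[
Y_w(Z)-Y_{w'}(Z)=T(w-w')+O(R^{-m\epsilon})
\]
on our ball. The triangular form of $T$ and the order of the subdivisions give
\begin{align*}
(Y_w(Z)-Y_{w'}(Z))_j&=O(\rho_j)\quad\text{for all }j,\\
(Y_w(Z)-Y_{w'}(Z))_i&=T_{ii}(w_i-w_i')+O(\rho_i(m)).
\end{align*}
Fix $w'$, and use the quaternionic affine coordinates $(Y-Y_{w'}(Z))_j/\rho_j$ and $R^\epsilon(Z-Z_0)/\kappa$. In these coordinates Lemma \ref{add} applies to the children $q'$ of $q$, and gives
\[
\sum_{q'}\CAP(S(q'))\lesssim(\log R)^n\CAP(S(q)).
\]
For a final cell $q$ and $w\in q$, test functions of the form $\varphi(Z)+\sum_i|(Y-Y_w(Z))_i/\rho_i^*|^2$ show that
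\[
\CAP(S(q))\gtrsim\CAP(S_w)\prod_i(\rho_i^*)^2\gtrsim\kappa|q|\CAP(S_w).
\]
Summing over the final cells proves \eqref{avg1}.
\end{proof}

\subsection{The diagonalizable case}
Assume (i), and choose $t_0$ with $P(t_0)\ne0$. The real matrices $A(t_0)^{-1}A(t)$ are simultaneously diagonalizable over $\C$. So, after fixed real changes of basis in $Y$ and in $\xi$, $A(t)$ is block diagonal, and each block $A_j(t)$ is of the form
\[
(l(t))\qquad\text{or}\qquad\begin{pmatrix}l(t)&-l'(t)\\ l'(t)&l(t)\end{pmatrix}
\]
with real linear forms $l,l'$. Let $n_j\in\{1,2\}$ be its size.

For dyadic numbers $s_j\lesssim1$, let $\mc Z$ be the part of the shell where $|A_j(Z)|\simeq s_j$ for all $j$. Let $M_0$ map the unit ball of $\R^k$ onto the ellipsoid
\[
\Big\{t:\ |t|^2+\sum_js_j^{-2}|A_j(t)|^2\le1\Big\}.
\]
Then $M_0^{-1}\mc Z$ is bounded. On this ellipsoid $|P|\lesssim s:=\prod_js_j^{n_j}$. By (CM), $|P|^{-\gamma}$ is integrable on the unit ball for $\gamma<k/d$, and hence
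\begin{equation}\label{CMuse}
\capa(\mc Z)\lesssim|\det M_0|\lesssim s^{k/d-\epsilon}.
\end{equation}
The same argument applies to the set where some $|A_j(Z)|\le R^{-C}$, which can therefore be discarded. This leaves $(\log R)^{O(1)}$ sets $\mc Z$.

Let $M_1$ be multiplication by $s_j$ on the $j$-th block. The family $M_1^{-1}A(M_0\,\cdot)$ is bounded. For $Z\in M_0^{-1}\mc Z$, its determinant at $Z\cdot(e+ie')$ is a product of $d$ linear forms in $e+ie'\in\C^3$, each of norm $\simeq1$. The null cone in $\C^3$ is irreducible and lies in no plane. By compactness, $\kappa(Z)\gtrsim1$ for this family. Apply Lemma \ref{avg} to it, with $O=M^{-1}O_\lambda$ and $M=M_1\oplus M_0$. By \eqref{Ocap},
\[
\|c_{\lambda,\mc Z}\|_1\lesssim R^{C\epsilon}|\det M_0|\,\frac{|K|\lambda^{-n}}{s\,|\det M_0|}=R^{C\epsilon}s^{-1}|K|\lambda^{-n}.
\]
Together with \eqref{interp} and \eqref{CMuse}, this gives $\lambda^k\|c_{\lambda,\mc Z}\|_{n/k}\lesssim R^{C\epsilon}|K|^{k/n}$. Summing over $\lambda$ and $\mc Z$ proves \eqref{Dgoal}.

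\subsection{The generic case}
Assume (ii). For dyadic $\kappa\lesssim1$, let $\mc Z$ be the part of the shell where $\kappa(Z)\simeq\kappa$, and put $\eta=\kappa^{1/(2k-3)}$. By (G3), for each $\gamma<1$ the set $\{t\in S^{k-1}:|P(t)|\lesssim\eta\}$ is covered by $O(\eta^{\gamma-k+1})$ caps of radius $\eta$. For each centre $t$, the $O(\eta)$-neighbourhood of $t\,\II$ in the shell lies in the image of a bounded ball under a real linear map of determinant $\eta^{k-1}$. Lemma \ref{zone} therefore gives
\[
\capa(\mc Z)\lesssim\kappa^{\gamma/(2k-3)} .
\]
The same bound lets us discard the set where $\kappa(Z)\le R^{-C}$. For the other $O(\log R)$ sets, \eqref{Ocap}, \eqref{interp} and Lemma \ref{avg} give
\[
\lambda^k\|c_{\lambda,\mc Z}\|_{n/k}\lesssim R^{C\epsilon}\,\kappa^{\frac1n\left(\frac{\gamma d}{2k-3}-k(4k+1)\right)}|K|^{k/n}.
\]
Since $d\ge8k^3>k(4k+1)(2k-3)$, the exponent of $\kappa$ is positive when $\gamma$ is close to $1$. This proves \eqref{Dgoal} and completes the proof of Theorem \ref{main}.

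\end{document}
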